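\documentclass[11pt]{article}
\usepackage[a4paper,margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,stmaryrd,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\I}{\mathbb I}
\newcommand{\bF}{\mathbb F}
\newcommand{\bB}{\mathbf B}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
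\newcommand{\cR}{\mathcal R}
\newcommand{\sH}{\mathscr H}
\newcommand{\su}{\mathsf u}
\newcommand{\sU}{\mathsf U}
\newcommand{\eps}{\varepsilon}
\newcommand{\sn}[1]{\llbracket #1\rrbracket}

\begin{document}
\title{Path-by-path and weak well-posedness of rough differential equations with distributional drift}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study differential equations with distributional drift and elliptic multiplicative fractional Brownian noise. For every Hurst parameter $H\in(0,1/2)$ we prove strong existence and path-by-path uniqueness when the drift has regularity $\alpha>1-1/(2H)$, which is the threshold of the additive case, and the diffusion coefficient has regularity above $1/H$. The noise may be lifted to any adapted geometric rough path in a finite Wiener chaos. For $\alpha>1/2-1/(2H)$ we prove weak existence and, for the canonical lift with $H>1/4$, uniqueness in law.
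\end{abstract}
\tableofcontents

\section{Introduction}
\subsection{Introduction}
Two thresholds govern equations with a drift $b\in\cC^\alpha$ and an additive fractional Brownian noise of Hurst parameter $H\le 1/2$. Strong existence and path-by-path uniqueness hold for $\alpha>1-1/(2H)$ \cite{CG16,GG25}, and weak well-posedness holds for $\alpha>1/2-1/(2H)$ \cite{BM}. For $H<1/2$ both conditions admit distributions. This article asks whether they remain sufficient for
\begin{equation}\label{eq:main}
X_t=x_0+\int_{s_0}^t b_r(X_r)\,dr+\int_{s_0}^t\sigma(X_r)\,d\bB_r ,\qquad t\in[s_0,1].
\end{equation}
Here $\bB$ is a rough path above a $d_0$-dimensional fractional Brownian motion $B$, and $\sigma:\R^d\to\R^{d\times d_0}$ is uniformly elliptic.

Dareiotis and Gerencs\'er \cite{DG} proved strong existence and path-by-path uniqueness for $H>1/3$ and $\alpha>(1-1/(2H))\vee0$. They also proved weak existence for $H\in(1/3,1/2]$ and $\alpha>1/2-1/(2H)$. Catellier and Duboscq \cite{CD} treated $H>1/4$ under the condition $\alpha>(3/2-1/(2H))\vee0$. Distributional drifts were reached by Dareiotis, Gerencs\'er, L\^e and Ling \cite{DGLL}. They obtain strong existence and uniqueness among adapted solutions for $\alpha>1-1/(2H)$, provided that $H\in(1/3,1/2)$, the lift is the canonical one, and $\sigma$ is smooth (their method needs at least $\cC^5$). For Brownian noise and integrable drifts, see Hao and L\^e \cite{HL}.

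To our knowledge, these works leave open path-by-path uniqueness with distributional drift, strong well-posedness with distributional drift for $H\le1/3$, and uniqueness in law below $1-1/(2H)$ for $H<1/2$. We address all three. The precise statements are Theorems \ref{thm:strong} and \ref{thm:weak}.

\begin{theorem}[Informal version]
Let $\sigma$ be uniformly elliptic, and let $\bB$ be an adapted geometric lift of $B$ in a finite Wiener chaos.
If $H\in(0,1/2)$, $\alpha>1-1/(2H)$, $b\in L_\infty\cC^\alpha$, and $\sigma\in\cC^\beta$ with $\beta>1/H$, then \eqref{eq:main} has a strong solution, and it is path-by-path unique.
If $H\in(0,1/2]$, $\alpha>1/2-1/(2H)$, $b\in L_\infty\cC^\alpha$, and $\sigma\in\cC^{\lfloor1/H\rfloor}$, then \eqref{eq:main} has a weak solution. It is unique in law if $H>1/4$ and $\bB$ is the canonical lift.
\end{theorem}

Such lifts exist for every $H\in(0,1/2]$. Since \cite{DG} covers $H\ge1/2$, the condition $\alpha>1-1/(2H)$ of the additive theory is therefore sufficient for multiplicative noise at every non-integer $H>0$.

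\subsection{Setup}
\emph{Probabilistic setup.} Let $H\in(0,1/2]$ and $N=\lfloor1/H\rfloor$. Let $W$ be a $d_0$-dimensional Wiener process with respect to a complete filtration $\bF=(\cF_t)_{t\in[0,1]}$, and write $\E^s=\E(\cdot|\cF_s)$. We set $B_t=\int_0^tK_H(t,r)\,dW_r$, where
\[
K_H(t,r)=c_H\Big((r/t)^{\frac12-H}(t-r)^{H-\frac12}+(\tfrac12-H)r^{\frac12-H}\int_r^tv^{H-\frac32}(v-r)^{H-\frac12}\,dv\Big)
\]
for $H<1/2$, and $K_{1/2}=1$. The processes $B$ and $W$ generate the same filtration. Both terms of the kernel are nonnegative, so for $s<t$
\begin{equation}\label{eq:LND}
B_t-\E^sB_t=\varsigma G,\qquad \varsigma=\varsigma(s,t)\ge c(t-s)^H,
\end{equation}
with $G$ a standard normal vector independent of $\cF_s$.

Let $\sH_k$ be the $L_2(\Omega)$-closure of the polynomials of degree at most $k$ in Wiener integrals of $W$. All $L_p$ norms, $p<\infty$, are equivalent on $\sH_k$, and $\sH_k\sH_l\subset\sH_{k+l}$. We call a random variable $\eta$ \emph{tame} if $\eta\ge1$ and $\E e^{\eta^2}\le5$.

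\emph{Function spaces.} For $\beta>0$, $\cC^\beta$ consists of the bounded functions with $k=\lceil\beta\rceil-1$ bounded derivatives, the last of which is $(\beta-k)$-H\"older continuous. For a distribution $f$ let $(f_j)_{j\ge0}$ be its Littlewood--Paley blocks. The spectrum of $f_0$ lies in a ball, and that of $f_j$, $j\ge1$, lies in $\{2^{j-1}\le|\zeta|\le2^{j+1}\}$. For $\alpha<0$ set $\|f\|_{\cC^\alpha}=\sup_j2^{j\alpha}\|f_j\|_\infty$.

The space $L_\infty\cC^\alpha$ consists of time-dependent $f$, with jointly measurable blocks, whose $\cC^\alpha$ norm is bounded in time. For such $f$, the norm $\|f_j\|_\infty$ is taken over time and space, and $f_j(X)$ denotes the function $r\mapsto f_j(r,X_r)$. We write $b^n=\sum_{j\le n}b_j$.

\emph{Rough paths.} The symbols $u,v,w$ denote words in the alphabet $\{1,\dots,d_0\}$, and $|w|$ is the length of $w$. Let $h\in(1/(N+1),H)$. An \emph{$h$-rough path} above $B$ is a continuous family $(\bB^w_{s,t})_{|w|\le N,\,s\le t}$ with $\bB^\emptyset=1$ and $\bB^i_{s,t}=B^i_t-B^i_s$. It is required to satisfy Chen's identity $\bB^w_{s,t}=\sum_{w=uv}\bB^u_{s,r}\bB^v_{r,t}$, the shuffle identities, and
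\[
\|\bB\|_h:=\max_{w}\sup_{s<t}\frac{|\bB^w_{s,t}|}{|t-s|^{|w|h}}<\infty .
\]
Thus all rough paths here are weakly geometric; see \cite{FV}.

With $V_i=\sum_k\sigma_{ki}\partial_k$, set
\[
\sigma_{i_1\cdots i_k}=V_{i_1}\cdots V_{i_k}\mathrm{id},\qquad \sigma_{i_1\cdots i_k,v}=V_{i_1}\cdots V_{i_k}\nabla\sigma_v .
\]
For a bounded measurable function $g$ of time define
\[
\cE_{s,t}(x)=\sum_{|w|\le N}\sigma_w(x)\bB^w_{s,t},\qquad \cI^w_{s,t}(g)=\int_s^t\bB^w_{s,r}\,g_r\,dr\quad(|w|<N).
\]
We write $\cI^w_I$ for $\cI^w_{s,t}$ when $I=[s,t]$.

We have $\bB_{r,t}=\bB_{s,r}^{-1}\bB_{s,t}$, and inversion reverses a word and multiplies by $(-1)^{|w|}$. Together with the shuffle identities, this gives universal constants such that
\begin{equation}\label{eq:twosided}
\bB^u_{s,r}\bB^v_{r,t}=\sum_{|w|+|w'|=|u|+|v|}c^{u,v}_{w,w'}\bB^w_{s,r}\bB^{w'}_{s,t},\qquad |u|+|v|<N .
\end{equation}
Put $\cG^w_{s,t}(x)=\sum_{|u|+|v|<N}\sum_{w'}c^{u,v}_{w,w'}\sigma_{u,v}(x)\bB^{w'}_{s,t}$. Then
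\[
\sum_{|w|<N}\cG^w_{s,t}(x)\cI^w_{s,t}(g)=\sum_{|u|+|v|<N}\sigma_{u,v}(x)\int_s^t\bB^u_{s,r}\,g_r\,\bB^v_{r,t}\,dr .
\]
This is the part that is linear in $g$ of the step-$N$ Taylor expansion of $dX=g\,dt+\sigma(X)\,d\bB$. If $\sigma\in\cC^N$, then the $\cG^w_{s,t}$ are bounded and Lipschitz in $x$, and $\cG^\emptyset_{s,t}=\I+O(|t-s|^h)$. For a path $X$ and a family $D=(D^w_{s,t})_{|w|<N}$, the remainder of the expansion is
\[
\cR_{s,t}(X,D)=X_t-\cE_{s,t}(X_s)-\sum_{|w|<N}\cG^w_{s,t}(X_s)D^w_{s,t}.
\]

\emph{Conventions.} Paths on $[s_0,1]$ are continued by their initial value to $[0,s_0]$. The letter $I$ denotes a closed dyadic interval and $J$ an arbitrary closed subinterval of $[0,1]$. Constants in $\lesssim$ may depend on the exponents, the dimensions, the bounds in the assumptions, and the parameter $K$ introduced in Section \ref{sec:reg}. They do not depend on $j$, $n$, the intervals, or the initial data.

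\subsection{Main results}
\begin{assumption}[$\mathbf A_{\rm lift}$]
Almost surely, $\bB$ is an $h$-rough path above $B$ for every $h\in(1/(N+1),H)$. For some $m_0$, each $\bB^w_{s,t}$ belongs to $\sH_{m_0}$ and is measurable with respect to the completion of $\sigma(W_r:r\le t)$.
\end{assumption}

For $H>1/4$ this holds for the \emph{canonical lift}. That lift is the limit in probability, in the $h$-H\"older rough path metric, of the iterated integrals of the dyadic piecewise linear approximations of $B$; see \cite{CQ} and \cite[Chapter~15]{FV}. For every $H\in(0,1/2)$ the assumption holds for the lift of Nualart and Tindel \cite[Theorem~1.1]{NT}, whose components are multiple Stratonovich integrals of $W$ over subsets of $[0,t]^{|w|}$.

By the Paley--Zygmund inequality, $\P(|F|\ge\|F\|_{L_2}/2)\ge c$ for all $F\in\sH_{m_0}$. Since $\|\bB\|_h$ is a.s.\ finite, $\mathbf A_{\rm lift}$ therefore implies
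\begin{equation}\label{eq:moments}
\|\bB^w_{s,t}\|_{L_p(\Omega)}\le C_{p,h}|t-s|^{|w|h}\qquad\text{for all }p<\infty,\ h<H .
\end{equation}

\begin{assumption}[$\mathbf A_{\rm strong}$]
$H\in(0,1/2)$, and for some $\alpha\in(1-\frac1{2H},0)$, $\beta\in(\frac1H,N+1]$ and $M,\lambda>0$ one has $\|b\|_{L_\infty\cC^\alpha}\le M$, $\|\sigma\|_{\cC^\beta}\le M$ and $\sigma\sigma^\top\succeq\lambda\I$.
\end{assumption}
\begin{assumption}[$\mathbf A_{\rm weak}$]
$H\in(0,1/2]$, and for some $\alpha\in(\frac12-\frac1{2H},0)$ and $M,\lambda>0$ one has $\|b\|_{L_\infty\cC^\alpha}\le M$, $\|\sigma\|_{\cC^N}\le M$ and $\sigma\sigma^\top\succeq\lambda\I$.
\end{assumption}
The upper bounds on $\alpha$ and $\beta$ are no restriction, since the spaces are nested. We define solutions by a local expansion, following Davie \cite{Dav08}.

\begin{definition}\label{def:sol}
\begin{enumerate}[(i)]
\item Fix $\omega$ such that $\bB(\omega)$ is a rough path. A continuous $X:[s_0,1]\to\R^d$ with $X_{s_0}=x_0$ is a \emph{solution} of \eqref{eq:main} if the limits $D^w_{s,t}=\lim_n\cI^w_{s,t}(b^n(X))$ exist and, for some $C<\infty$ and $\mu>1$,
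\begin{equation}\label{eq:sol}
|D^w_{s,t}|\le C|t-s|^{(1+H)/2},\qquad|\cR_{s,t}(X,D)|\le C|t-s|^\mu
\end{equation}
for all $|w|<N$ and $s_0\le s\le t\le1$.
\item A \emph{weak solution} consists of a filtered probability space, a Wiener process $W$ on it, and an adapted process $X$ that is almost surely a solution. Here $B$ and $\bB$ are the given functionals of $W$. The solution is \emph{strong} if $X$ is adapted to the completed filtration of $B$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:strong}
Assume $\mathbf A_{\rm lift}$ and $\mathbf A_{\rm strong}$. There is an event $\widehat\Omega$ of probability one such that, for all $\omega\in\widehat\Omega$, $s_0\in[0,1)$ and $x_0\in\R^d$, equation \eqref{eq:main} has exactly one solution. This solution is the uniform limit of the solutions with drift $b^n$, and it defines a strong solution.
\end{theorem}

\begin{theorem}\label{thm:weak}
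Assume $\mathbf A_{\rm lift}$ and $\mathbf A_{\rm weak}$, and let $s_0\in[0,1)$, $x_0\in\R^d$. Then \eqref{eq:main} has a weak solution. If $H>1/4$ and $\bB$ is the canonical lift, then the law of $(X,B)$ is the same for all weak solutions.
\end{theorem}

Both theorems rest on Proposition \ref{prop:reg}, which estimates integrals of a single block $b_j$ along a process. On a time scale slightly longer than $2^{-j/H}$ we replace the process by its Taylor polynomial $\cE$. Conditionally on the past, this polynomial is a nondegenerate Gaussian vector plus a small element of a finite chaos. A Taylor expansion of $b_j$ and integration by parts in $\R^{d_0}$ show that the conditional mean is negligible. What remains is a martingale with bounded increments. No Malliavin derivative of a flow appears, which is why neither extra smoothness of $\sigma$ nor $H>1/4$ is needed for this estimate.

Several ingredients come from earlier work. Freezing an equation over a time step tuned to a frequency goes back to \cite{FP,DR}. The splitting into a martingale and a conditional mean is the mechanism behind \cite{Dav07} and the stochastic sewing lemma \cite{Le}. Comparison with the driftless flow, and a joint lift of the noise and $\int\nabla b(X)\,dr$, are used in \cite{DGLL}; for the former see also \cite{CD,HL}. We pass from H\"older continuity of flows to path-by-path uniqueness by Shaposhnikov's argument \cite{Sha}, as do \cite{DG,HL}. Uniqueness in law follows from a time-discrete multiplicative version of the generalised coupling of \cite{BM}; see also \cite{KS}.

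\begin{remark}
If $b$ is H\"older continuous, Definition \ref{def:sol} says that $X_t-\cE_{s,t}(X_s)-\int_s^tb_r(X_r)\,dr=O(|t-s|^\mu)$ for some $\mu>1$. Every solution in the sense of \cite{DG} satisfies this. Under $\mathbf A_{\rm strong}$ the terms other than $D^\emptyset$ matter only for $H\le1/4$; see Remark \ref{rem:simple}. That remark also explains why the choice of the approximation $b^n$ is immaterial.
\end{remark}

\begin{remark}
For every $\alpha<1-1/(2H)$, Hess-Childs and Rowan \cite{HR} construct drifts in $L_\infty\cC^\alpha$, with $d=2$ and $\sigma=\I$, for which solutions started arbitrarily close together near time zero separate macroscopically. In this sense the condition on $\alpha$ in Theorem \ref{thm:strong} is sharp up to the endpoint. The condition $\beta>1/H$ is the one that deterministic rough path theory requires already for $b=0$.
\end{remark}

\begin{remark}
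We do not treat the endpoints, or uniqueness in law for non-canonical lifts. For $\alpha>0$ and $H>1/3$, \cite{DG} allows arbitrary adapted lifts, and that part of their theorem is not contained in ours.
\end{remark}

\section{Regularisation estimates}\label{sec:reg}
\subsection{Exponents and regular drifts}
Put $a=1$ under $\mathbf A_{\rm strong}$ and $a=1/2$ under $\mathbf A_{\rm weak}$. Set
\[
\gamma=\tfrac12+aH<1,\qquad\gamma_0=\tfrac{1+H}2\le\gamma .
\]
Fix $\kappa\in(0,H/4]$ with $5\kappa\le\frac12+(\alpha-a)H$. Then fix $\delta\in(0,\kappa]$ so small that $h=H-\delta$ and $H^+=H+\delta$ satisfy
\[
(N+1)h>1,\qquad\tfrac12+(\alpha-a)H^+\ge4\kappa,
\]
and also $\beta h>1$ under $\mathbf A_{\rm strong}$. Let $\mu_0=(1+H)\wedge(N+1)h>1$.

The time scale attached to the $j$-th block is $\eps_j=2^{-\lceil j/H^+\rceil}$, so that $2^j\asymp\eps_j^{-H^+}$. Our choices give
\begin{equation}\label{eq:bj}
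\|b_j\|_\infty\lesssim\eps_j^{\gamma-1+4\kappa},\qquad2^{ja}\|b_j\|_\infty\lesssim\eps_j^{4\kappa-1/2},\qquad2^j\eps_j^\gamma\|b_j\|_\infty\lesssim\eps_j^{3\kappa}.
\end{equation}

For $\nu\in(0,1)$ define
\[
\sn g_{\nu;J}=\max_{|w|<N}\sup_{[s,t]\subset J}\frac{|\cI^w_{s,t}(g)|}{|t-s|^{\nu+|w|h}},\qquad
\Lambda_{\nu;J}(X)=\sup_{[s,t]\subset J}\frac{|X_t-\cE_{s,t}(X_s)|}{|t-s|^\nu}.
\]
Suppose that $\|\bB\|_h\le K$ and that $g$ is bounded. Then $\sn g_{\nu;J}\le K\|g\|_\infty|J|^{1-\nu}$, and $\sn g_{\nu;J}$ is continuous in the endpoints of $J$. If $[s,t]$ is partitioned into countably many intervals $[s_k,t_k]$, then Chen's identity gives
\begin{equation}\label{eq:chen}
\cI^w_{s,t}(g)=\sum_k\sum_{w=uv}\bB^u_{s,s_k}\cI^v_{s_k,t_k}(g).
\end{equation}
Every interval is, up to its endpoints, a union of non-overlapping dyadic intervals, at most two of each length. Hence
\begin{equation}\label{eq:dyadic}
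\sn g_{\nu;J}\lesssim\max_{|w|<N}\sup_{I\subset J}|I|^{-\nu-|w|h}|\cI^w_I(g)| .
\end{equation}
Likewise, a bound on $\sn g_{\nu;J}$ for all $|J|\le\ell$ extends to all $J$ at the cost of a factor $C/\ell$.

The following deterministic lemma is proved in the Appendix.

\begin{lemma}\label{lem:det}
Let $\|\bB\|_h\le K$, $\sigma\in\cC^\beta$ with $\beta>1/h$, and $c\in L_\infty\cC^2$. There is a continuous flow $\psi_{s,t}=\psi_{r,t}\circ\psi_{s,r}$ on $\R^d$, depending measurably on the restrictions of $\bB$ and $c$ to $[s,t]$, with the following property. If $B^k$ are Lipschitz paths whose iterated integrals converge uniformly to $\bB$ and are bounded in $\|\cdot\|_h$, then the flows of $dX=c_t(X)\,dt+\sigma(X)\,dB^k$ converge uniformly to $\psi$.

Moreover, let $\nu\in(1/2,1)$ and $X=\psi_{s_0,\cdot}(x)$.
\begin{enumerate}[(i)]
\item Suppose that $A\ge1$, $J\subset[s_0,1]$, $|J|\le A^{-1/\nu}$ and $\sn{c(X)}_{\nu;J}\le A$. Then for $[s,t]\subset J$
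\[
\big|\cR_{s,t}\big(X,\cI(c(X))\big)\big|\lesssim\big(A^{1/\nu}|t-s|\big)^{2\nu\wedge(N+1)h},\qquad\Lambda_{\nu;J}(X)\lesssim A .
\]
\item Let $A(x)$ be the infimum of all $A\ge1$ such that $\sn{(c,\nabla c)(X)}_{\nu;J}\le A$ whenever $J\subset[s_0,1]$ and $|J|\le A^{-1/\nu}$. Then
\[
\sup_t|\psi_{s_0,t}(x)-\psi_{s_0,t}(y)|\le|x-y|\int_0^1\exp\big(CA(x+\theta(y-x))^{1/\nu}\big)\,d\theta .
\]
\end{enumerate}
The constants do not depend on $c$. They depend on $\sigma$ only through $\|\sigma\|_{\cC^N}$ in (i), and only through $\|\sigma\|_{\cC^\beta}$ in (ii).
\end{lemma}

We call $\psi$ the flow with drift $c$.

\subsection{A single frequency}
For $j\ge1$ and $r\in[\eps_j,1]$ set
\[
r_j=\eps_j(\lfloor r/\eps_j\rfloor-1),\qquad\rho_j(r)=\sum_{1\le|w|\le N}\eps_j^{-|w|h}|\bB^w_{r_j,r}| ,
\]
so that $\eps_j\le r-r_j<2\eps_j$. Let $n_0=\lceil1/\delta\rceil$ and $q=6n_0$. By \eqref{eq:moments} with exponent $H-\delta/2$ we have $\E\rho_j(r)^q\le C\eps_j^3$. Hence
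\[
\xi=\sum_{j\ge1}\eps_j^{-2}\int_{\eps_j}^1\big(\rho_j(r)^q+\E^{r_j}\rho_j(r)^q\big)\,dr
\]
is integrable. The events
\[
\Omega_K=\{\|\bB\|_h\le K,\ \xi\le K\},\qquad K\in\mathbb N,
\]
therefore increase to an event of probability one.

In this subsection $\sigma$ and $\tilde\sigma$ are bounded by $M$ in $\cC^N$ and elliptic with constant $\lambda$. A tilde marks objects built from $\tilde\sigma$.

\begin{lemma}\label{lem:gauss}
Let $j\ge1$, $r\in[\eps_j,1]$, $s=r_j$ and $|w|<N$. Let $x$ be $\cF_s$-measurable, and let $g$ be a bounded function with spectrum in $\{2^{j-1}\le|\zeta|\le2^{j+1}\}$. Then almost surely
\[
\big|\E^s\big[\bB^w_{s,r}\,g(\cE_{s,r}(x))\big]\big|\lesssim\|g\|_\infty\,\eps_j^{1+|w|h}\big(1+\E^s\rho_j(r)^q\big).
\]
\end{lemma}

\begin{proof}
Write $\eps=\eps_j$, $\rho=\rho_j(r)$, and $B_r-\E^sB_r=\varsigma G$ as in \eqref{eq:LND}. Then $2^j\varsigma\gtrsim\eps^{-\delta}$. We first show that, for $F\in\sH_k$ and $\cF_s$-measurable $y$,
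\begin{equation}\label{eq:ibp}
\big|\E^s[F\,g(y+\varsigma\sigma(x)G)]\big|\le C_k\,\eps\,\|g\|_\infty(\E^sF^2)^{1/2}.
\end{equation}

Every Wiener integral is the sum of an $\cF_s$-measurable variable, a linear function of $G$, and a Gaussian variable independent of $\cF_s\vee\sigma(G)$. Therefore $\E(F|\cF_s\vee\sigma(G))=P(G)$, where $P$ is a polynomial of degree at most $k$ with $\cF_s$-measurable coefficients. This is clear for polynomial $F$, and it extends to $\sH_k$ by the orthogonality of Hermite polynomials. The coefficients of $P$ are bounded by $C_k(\E^sF^2)^{1/2}$.

By Bernstein's inequality, $g=\Delta^{n_0}\bar g$ with $\|\bar g\|_\infty\lesssim2^{-2n_0j}\|g\|_\infty$. The matrix $\sigma(x)$ has a right inverse bounded in terms of $M$ and $\lambda$. So each derivative of $\bar g$ at $y+\varsigma\sigma(x)z$ equals $\varsigma^{-1}$ times a derivative in $z$ in a bounded direction. Integrating by parts $2n_0$ times in
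\[
\int P(z)\,(\Delta^{n_0}\bar g)(y+\varsigma\sigma(x)z)\,e^{-|z|^2/2}\,dz
\]
gives \eqref{eq:ibp}, because $(2^j\varsigma)^{-2n_0}\lesssim\eps$.

Now write $\cE_{s,r}(x)=y+\varsigma\sigma(x)G+Q$, where
\[
y=x+\sigma(x)\E^s(B_r-B_s),\qquad Q=\sum_{2\le|v|\le N}\sigma_v(x)\bB^v_{s,r}.
\]
Since $2h-H^+=H-3\delta\ge\delta$, we have $2^j|\bB^v_{s,r}|\lesssim\eps^\delta\rho$ for $|v|\ge2$. Expand $g$ around $y+\varsigma\sigma(x)G$ up to order $n_0-1$. After multiplication by $\bB^w_{s,r}$, the Taylor remainder is at most
\[
C\|g\|_\infty|\bB^w_{s,r}|(2^j|Q|)^{n_0}\lesssim\|g\|_\infty\eps^{1+|w|h}(1+\rho)^{n_0+1}.
\]
The term of order $k<n_0$ is a linear combination, with bounded $\cF_s$-measurable coefficients, of expressions
\[
F\,(\partial^kg)(y+\varsigma\sigma(x)G),\qquad F=\bB^w_{s,r}\bB^{v_1}_{s,r}\cdots\bB^{v_k}_{s,r}\in\sH_{n_0m_0},\quad|v_i|\ge2 .
\]
The function $\partial^kg$ has spectrum in the same annulus, and $\|\partial^kg\|_\infty\lesssim2^{jk}\|g\|_\infty$. Moreover $2^{jk}|F|\lesssim\eps^{|w|h}(1+\rho)^{n_0}$. Applying \eqref{eq:ibp} to each expression finishes the proof.
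\end{proof}

\begin{proposition}\label{prop:reg}
Let $f$ be a time-dependent distribution with bounded measurable blocks, and let $X,\tilde X$ be continuous adapted processes. Let $K\in\mathbb N$, and let $m\ge\|\sigma-\tilde\sigma\|_{\cC^{N-1}}$ be a positive number. There is a tame $\eta$ such that almost surely on $\Omega_K$ the following hold for all $j\ge0$, all dyadic $I$ and all $|w|<N$. Write
\[
\mathsf M=\sqrt{1+j}\;\eta\,(\eps_j\wedge|I|)^{1/2}|I|^{1/2},\qquad\mathsf R=\one_{\eps_j<|I|}\,2^j\eps_j^\gamma|I| .
\]
\begin{enumerate}[(a)]
\item $|\cI^w_I(f_j(X))|\lesssim\|f_j\|_\infty|I|^{|w|h}\big(\mathsf M+(1+\Lambda_{\gamma;I}(X))\mathsf R\big)$.
\item If $|X-\tilde X|\le m$ on $I$, then
\[
|\cI^w_I(f_j(X)-f_j(\tilde X))|\lesssim\|f_j\|_\infty|I|^{|w|h}\Big((1\wedge2^jm)\mathsf M+\big(1+\Lambda_{\gamma;I}(X)+\tilde\Lambda_{\gamma;I}(\tilde X)\big)\mathsf R\Big).
\]
\end{enumerate}
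\end{proposition}

\begin{proof}
We prove (b). For (a), delete all terms and conditions containing $\tilde X$ and replace $1\wedge2^jm$ by $1$. Assume $\|f_j\|_\infty=1$, so that $\|\nabla f_j\|_\infty\lesssim2^j$. Write
\[
I=[s,t],\qquad\eps=\eps_j,\qquad\varpi=|I|^{|w|h},\qquad m_j=1\wedge2^jm .
\]
On the event $E=\Omega_K\cap\{\sup_I|X-\tilde X|\le m\}$ the integrand is at most $C\varpi m_j$. This settles the case $\eps\ge|I|$, which includes $j=0$. If $\eps<|I|$, it allows us to discard the integral over $[s,s+\eps]$.

For $r\in[s+\eps,t]$ we have $r_j\ge s$. Define
\[
F_r=\chi_r\,\bB^w_{s,r}\Big(f_j\big(r,\cE_{r_j,r}(X_{r_j})\big)-f_j\big(r,\tilde\cE_{r_j,r}(\tilde X_{r_j})\big)\Big),
\]
where $\chi_r$ is the indicator of the $\cF_{r_j}$-measurable event
\[
\big\{|X_{r_j}-\tilde X_{r_j}|\le m,\ \ |\bB^u_{s,r_j}|\le K|I|^{|u|h}\text{ for all }u\big\}.
\]
On $E$ we have $\chi_r=1$. Replacing the integrand by $F_r$ therefore changes the integral by at most $C\varpi(\Lambda_{\gamma;I}(X)+\tilde\Lambda_{\gamma;I}(\tilde X))\mathsf R$.

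The following three bounds hold on all of $\Omega$. They follow from $\bB^w_{s,r}=\sum_{w=uv}\bB^u_{s,r_j}\bB^v_{r_j,r}$, with $\rho=\rho_j(r)$:
\[
|F_r|\lesssim\varpi(1+\rho),\qquad|F_r|\one_{\rho\le1}\lesssim\varpi m_j,\qquad|\E^{r_j}F_r|\lesssim\varpi\eps(1+\E^{r_j}\rho^q).
\]
The second uses $|\sigma_v(x)-\tilde\sigma_v(\tilde x)|\lesssim|x-\tilde x|+m$. The third is Lemma \ref{lem:gauss}, applied to each of the two terms of $F_r$. With $\Phi_r=F_r\one_{\rho\le1}$ we obtain
\[
\big|F_r-(\Phi_r-\E^{r_j}\Phi_r)\big|\le|F_r|\one_{\rho>1}+|\E^{r_j}F_r|+\E^{r_j}\big(|F_r|\one_{\rho>1}\big)\lesssim\varpi\big(\eps+\rho^q+\E^{r_j}\rho^q\big).
\]
On $\Omega_K$ the integral of the right-hand side over $[s+\eps,t]$ is at most $C\varpi(\eps|I|+\eps^2\xi)\lesssim\varpi\mathsf R$.

It remains to bound $S_{j,I,w}=\int_{s+\eps}^t(\Phi_r-\E^{r_j}\Phi_r)\,dr$. The integral over $[k\eps,(k+1)\eps]$ is $\cF_{(k+1)\eps}$-measurable, is centred given $\cF_{(k-1)\eps}$, and is bounded by $C\varpi m_j\eps$. The even and the odd values of $k$ thus give two martingales with at most $|I|/\eps$ steps each. By the Azuma--Hoeffding inequality,
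\[
\P\big(|S_{j,I,w}|>x\,\varpi m_j(\eps|I|)^{1/2}\big)\le4e^{-cx^2},\qquad x\ge0 .
\]
For each $j$ there are at most $C2^{Cj}$ pairs $(I,w)$ with $|I|>\eps_j$. A union bound shows that
\[
\sup_{j,I,w}\frac{|S_{j,I,w}|}{\sqrt{1+j}\,\varpi m_j(\eps_j|I|)^{1/2}}
\]
has a Gaussian tail. It is therefore bounded by a constant times a tame variable.
\end{proof}

\begin{corollary}\label{cor:reg}
Let $\nu\in(1/2,1)$ satisfy $\nu+\gamma\ge1+H$, and suppose that $\|f_j\|_\infty\lesssim\eps_j^{\nu-1+2\kappa}$. For every continuous adapted $X$ and every $K$ there is a tame $\eta$ such that almost surely on $\Omega_K$, for all $j$ and $J$,
\[
\sn{f_j(X)}_{\nu;J}\lesssim\eps_j^\kappa\big(\eta+|J|^{1-\nu}\Lambda_{\gamma;J}(X)\big).
\]
This applies to $f=b$ with $\nu=\gamma$. Under $\mathbf A_{\rm strong}$ it also applies to $f=\nabla b$ with $\nu=1/2+\kappa$.
\end{corollary}

\begin{proof}
Since $(\eps_j\wedge|I|)^{1/2}\le\eps_j^{1-\nu}|I|^{\nu-1/2}$, we have $\|f_j\|_\infty\mathsf M\lesssim\eps_j^\kappa\eta|I|^\nu$. Since $\nu+\gamma-1-H^+\ge-\kappa$, we have $\|f_j\|_\infty\mathsf R\lesssim\eps_j^\kappa|I|$. Now use Proposition \ref{prop:reg}(a) and \eqref{eq:dyadic}. The two special cases follow from \eqref{eq:bj}.
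\end{proof}

\subsection{A priori bound}
We allow a bounded control $\su$, which will be needed in Section \ref{sec:weak}.

\begin{lemma}\label{lem:apriori}
Let $\sigma\in\cC^\beta$ for some $\beta>1/h$, with $\|\sigma\|_{\cC^N}\le M$ and $\sigma\sigma^\top\succeq\lambda\I$. Let $\su$ be progressively measurable with $|\su|\le1$. Let $X=\psi_{s_0,\cdot}(x)$, where $\psi$ is the flow with drift $c=b^n+\sigma\su$. For each $K$ there are a tame $\eta$ and a constant $C_*$ such that, with $A=C_*\eta$, almost surely on $\Omega_K$
\[
\sn{c(X)}_{\gamma;J}\le A,\qquad\Lambda_{\gamma;J}(X)\lesssim A,\qquad\sn{b_j(X)}_{\gamma;J}\lesssim A\eps_j^\kappa
\]
for all $j$ and all $J\subset[s_0,1]$ with $|J|\le A^{-1/\gamma}$. The constants do not depend on $n$, $\su$, $s_0$, $x$ or $\|\sigma\|_{\cC^\beta}$.
\end{lemma}

\begin{proof}
Take $\eta$ from Corollary \ref{cor:reg} with $f=b$. Suppose that $|J|\le A^{-1/\gamma}$ and $\sn{c(X)}_{\gamma;J}\le A$. Lemma \ref{lem:det}(i) gives $\Lambda_{\gamma;J}(X)\lesssim A$. Summing the bound of the corollary over $j\le n$, we get
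\[
\sn{c(X)}_{\gamma;J}\le C\eta+CA^{-(1-\gamma)/\gamma}A\le A/2,
\]
provided that $C_*$ is large. The left-hand side is continuous in the right endpoint of $J$ and vanishes when $|J|=0$. So the first bound holds whenever $|J|\le A^{-1/\gamma}$. The other two follow from Lemma \ref{lem:det}(i) and the corollary.
\end{proof}

\section{The strong regime}\label{sec:strong}
In this section $\mathbf A_{\rm lift}$ and $\mathbf A_{\rm strong}$ are in force, so $\gamma=1/2+H$. We fix $K$ and construct a subset of $\Omega_K$ of full measure on which the conclusion of Theorem \ref{thm:strong} holds. The event $\widehat\Omega$ is the union of these subsets over $K$.

Let $\psi^n$ be the flow with drift $b^n$, and let $\phi$ be the flow with drift $0$. By Lemma \ref{lem:det}, on $\Omega_K$
\begin{equation}\label{eq:phi}
|\phi_{s,t}(x)-\cE_{s,t}(x)|\lesssim|t-s|^{\mu_0},\qquad|\phi_{s,t}(x)-\phi_{s,t}(y)|\lesssim|x-y| .
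\end{equation}

\subsection{Stability}
\begin{lemma}\label{lem:stab}
For all $p\ge1$, uniformly in $n,s,x,y$,
\begin{equation}\label{eq:stab}
\E\Big[\one_{\Omega_K}\sup_{t\in[s,1]}|\psi^n_{s,t}(x)-\psi^n_{s,t}(y)|^p\Big]\le C_p|x-y|^p .
\end{equation}
Consequently, almost surely on $\Omega_K$, for all integers $p>2d$ and $R\ge1$ there is $\Theta<\infty$ such that for infinitely many $n$
\begin{equation}\label{eq:holder}
|\psi^n_{s,t}(x)-\psi^n_{s,t}(y)|\le\Theta\,2^{2k/p}|x-y|^{1-2d/p}
\end{equation}
for all $k\ge0$, $s\in2^{-k}\Z\cap[0,1]$, $t\in[s,1]$ and $|x|,|y|\le R$.
\end{lemma}

\begin{proof}
Let $X=\psi^n_{s,\cdot}(x)$ and $\nu=1/2+\kappa\le\gamma$. Take $\eta$ and $A$ from Lemma \ref{lem:apriori} with $\su=0$, and take $\eta'$ from Corollary \ref{cor:reg} with $f=\nabla b$. On $\Omega_K$, for $|J|\le A^{-1/\gamma}$, we get
\[
\sn{(b^n,\nabla b^n)(X)}_{\nu;J}\lesssim\eta+\eta' .
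\]
Thus the quantity $A(x)$ of Lemma \ref{lem:det}(ii) is at most $C(\eta+\eta')$. Since $1/\nu<2$, the expectation of $\one_{\Omega_K}\exp(pCA(x)^{1/\nu})$ is bounded uniformly in $n,s,x$. Lemma \ref{lem:det}(ii) and Jensen's inequality give \eqref{eq:stab}.

Let $\Theta^n_s$ be the $(1-2d/p)$-H\"older seminorm of the map $x\mapsto\psi^n_{s,\cdot}(x)\in C([s,1])$ on $\{|x|\le R\}$. Kolmogorov's criterion bounds $\E[\one_{\Omega_K}(\Theta^n_s)^p]$ uniformly in $n$ and $s$. By Fatou's lemma,
\[
\liminf_{n\to\infty}\sum_{k\ge0}2^{-2k}\sum_{s\in2^{-k}\Z\cap[0,1]}(\Theta^n_s)^p<\infty
\]
almost surely on $\Omega_K$. This gives \eqref{eq:holder}.
\end{proof}

\subsection{Integrals along arbitrary paths}
Call a continuous path $X$ \emph{$R$-admissible} on $J$ if $|X|\le R$ on $J$ and
\[
|X_t-\phi_{s,t}(X_s)|\le|t-s|^{1/2}\qquad\text{for all }[s,t]\subset J .
\]
No adaptedness is involved. For dyadic $I=[s,t]$ set $T^{j,w}_I(x)=\cI^w_I\big(b_j(\phi_{s,\cdot}(x))\big)$.

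\begin{lemma}\label{lem:path}
Almost surely on $\Omega_K$ there is a finite $L\ge1$ such that the following holds. For all integers $R\ge2$, all $J$, all paths $X$ that are $R$-admissible on $J$, all $j$, all $|w|<N$ and all dyadic $I=[s,t]\subset J$,
\begin{align}
\sn{b_j(X)}_{\gamma;J}&\le L\sqrt{\log R}\;\eps_j^\kappa,\label{eq:path1}\\
|\cI^w_I(b_j(X))-T^{j,w}_I(X_s)|&\le L\sqrt{\log R}\;\eps_j^\kappa|I|^{1+\kappa+|w|h}.\label{eq:path2}
\end{align}
\end{lemma}

\begin{proof}
The value of $L$ may change from line to line. We first show that, for $|x|,|y|\le R+1$ with $|x-y|\le|I|^{1/2}$,
\begin{align}
|T^{j,w}_I(x)|&\le L\sqrt{\log R}\;\eps_j^\kappa|I|^{\gamma+|w|h},\label{eq:T1}\\
|T^{j,w}_I(x)-T^{j,w}_I(y)|&\le L\sqrt{\log R}\;\eps_j^\kappa|I|^{1+\kappa+|w|h}.\label{eq:T2}
\end{align}
From \eqref{eq:bj} and \eqref{eq:phi} we have the crude bounds
\[
|T^{j,w}_I(x)|\lesssim\eps_j^{\gamma-1+4\kappa}|I|^{1+|w|h},\qquad|T^{j,w}_I(x)-T^{j,w}_I(y)|\lesssim\eps_j^{4\kappa-1/2}|I|^{1+|w|h}|x-y| .
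\]
These imply \eqref{eq:T1} and \eqref{eq:T2} if $\eps_j\ge|I|$.

Let $\eps_j<|I|$. By the second crude bound, rounding $x$ and $y$ to the grid $\eps_j\Z^d$ costs at most $C\eps_j^{4\kappa+1/2}|I|^{1+|w|h}$. So it suffices to treat grid points with $|x|,|y|\le R+1+\sqrt d$ and $|x-y|\le C|I|^{1/2}$. For each such triple $(I,x,y)$, apply Proposition \ref{prop:reg} to $\phi_{s,\cdot}(x)$ and $\phi_{s,\cdot}(y)$, with $\tilde\sigma=\sigma$ and $m=C'|I|^{1/2}$. By \eqref{eq:phi} and \eqref{eq:bj},
\begin{align*}
|T^{j,w}_I(x)|&\lesssim\sqrt{1+j}\,\eta\,\eps_j^{\gamma-1/2+4\kappa}|I|^{1/2+|w|h}+\eps_j^{3\kappa}|I|^{1+|w|h},\\
|T^{j,w}_I(x)-T^{j,w}_I(y)|&\lesssim\big(\sqrt{1+j}\,\eta\,\eps_j^{4\kappa}+\eps_j^{3\kappa}\big)|I|^{1+|w|h},
\end{align*}
with a tame $\eta$ that depends on the triple. For given $j$ and $R$ there are at most $CR^{2d}\eps_j^{-2d-1}$ triples. By the Borel--Cantelli lemma, almost surely all these variables satisfy $\eta\le L\sqrt{(1+j)\log R}$. Since $\eps_j<|I|$, this proves \eqref{eq:T1} and \eqref{eq:T2}.

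Now let $X$ be $R$-admissible on $J\supset I$. For $r\in I$, let $r^k$ be the left endpoint of the dyadic interval of length $2^{-k}|I|$ that contains $r$. Put
\[
S_k=\int_I\bB^w_{s,r}\,b_j\big(r,\phi_{r^k,r}(X_{r^k})\big)\,dr .
\]
Then $S_0=T^{j,w}_I(X_s)$ and $S_k\to\cI^w_I(b_j(X))$.

For a dyadic $I'\subset I$ of length $2^{-k}|I|$, $k\ge1$, let $s'$ be its left endpoint and $s''$ that of its parent. By the flow property and \eqref{eq:chen},
\[
S_k-S_{k-1}=\sum_{I'}\sum_{w=uv}\bB^u_{s,s'}\Big(T^{j,v}_{I'}(X_{s'})-T^{j,v}_{I'}\big(\phi_{s'',s'}(X_{s''})\big)\Big).
\]
By admissibility the two arguments differ by at most $|I'|^{1/2}$. So \eqref{eq:T2} gives
\[
|S_k-S_{k-1}|\lesssim L\sqrt{\log R}\;\eps_j^\kappa\,2^{-k\kappa}|I|^{1+\kappa+|w|h}.
\]
Summing over $k$ proves \eqref{eq:path2}. Together with \eqref{eq:T1} and \eqref{eq:dyadic}, this proves \eqref{eq:path1}.
\end{proof}

For the rest of the section fix $\omega\in\Omega_K$ for which Lemmas \ref{lem:stab} and \ref{lem:path} hold.

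\begin{lemma}\label{lem:uniform}
For every sufficiently large integer $R$ there is $\ell_R>0$ with the following property. For all $n$, $s_0$ and $|x|\le R/2$, the path $X=\psi^n_{s_0,\cdot}(x)$ is $R$-admissible on every $J\subset[s_0,1]$ with $|J|\le\ell_R$. Moreover, for $[s,t]\subset J$,
\[
\big|\cR_{s,t}\big(X,\cI(b^n(X))\big)\big|\lesssim|t-s|^{\mu_0},\qquad|X_t-X_s|\lesssim|t-s|^h .
\]
\end{lemma}

\begin{proof}
Let $J$ be an interval at whose left endpoint $|X|\le R-1$, and suppose that $\sn{b^n(X)}_{\gamma_0;J}\le1$. Lemma \ref{lem:det}(i) with $A=1$ and \eqref{eq:phi} give the two displayed bounds, and also $|X_t-\phi_{s,t}(X_s)|\lesssim|t-s|^{\gamma_0}$. If $|J|$ is smaller than a constant, then $X$ oscillates by at most $1$ on $J$ and is $R$-admissible there. By \eqref{eq:path1},
\[
\sn{b^n(X)}_{\gamma_0;J}\lesssim L\sqrt{\log R}\;|J|^{H/2}.
\]
The left-hand side is thus at most $1/2$ if $|J|\le\ell_R:=c(L^2\log R)^{-1/H}$, with $c$ small. By continuity in the right endpoint, our supposition holds for every such $J$.

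For large $R$ we have $1+1/\ell_R\le R/2-1$. Induction over consecutive intervals of length $\ell_R$ then shows that $|X|\le R-1$ on all of $[s_0,1]$.
\end{proof}

\subsection{Strong existence and path-by-path uniqueness}
\begin{proof}[Proof of Theorem \ref{thm:strong}]
Constants in this proof may depend on $\omega$, on $R$ and on the solutions considered, but not on $n$, $k$ or the times.

\emph{Existence.} Take $R\ge2|x_0|$ large and let $X^n=\psi^n_{s_0,\cdot}(x_0)$. By Lemma \ref{lem:uniform} the family $(X^n)$ is relatively compact in $C([s_0,1])$. Let $X$ be the limit of a subsequence. It is $R$-admissible on intervals of length at most $\ell_R$. By \eqref{eq:path1} and \eqref{eq:chen}, both $\sn{b_j(X^n)}_{\gamma;[s_0,1]}$ and $\sn{b_j(X)}_{\gamma;[s_0,1]}$ are at most $C\eps_j^\kappa$. Dominated convergence in $j$ gives, along the subsequence,
\[
\cI^w_{s,t}(b^n(X^n))\to D^w_{s,t}:=\sum_j\cI^w_{s,t}(b_j(X)),\qquad|D^w_{s,t}|\le C|t-s|^\gamma .
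\]
The remainder bound of Lemma \ref{lem:uniform} passes to the limit for $t-s\le\ell_R$. For $t-s>\ell_R$ it is trivial, because all terms are bounded. So $X$ is a solution.

\emph{Uniqueness.} Let $X$ be any solution, with exponent $\mu$ in \eqref{eq:sol}, and take $R\ge2\sup|X|$ large. By \eqref{eq:sol} and \eqref{eq:phi} we have $|X_t-\phi_{s,t}(X_s)|\le C|t-s|^{\gamma_0}$. Hence $X$ is $h$-H\"older continuous and is $R$-admissible on all short intervals.

Let $I=[s,t]\subset[s_0,1]$ be a short dyadic interval and let $Y=\psi^n_{s,\cdot}(X_s)$. Both $X$ and $Y$ are $R$-admissible on $I$, and they agree at $s$. We use \eqref{eq:path2} for both paths when $j\le n$, and \eqref{eq:path1} when $j>n$. This gives
\[
|D^w_{s,t}-\cI^w_{s,t}(b^n(Y))|\le C|I|^{1+\kappa}+C\eps_n^\kappa .
\]
Comparing the expansions of $X$ and $Y$, with $\mu_1=\mu\wedge\mu_0\wedge(1+\kappa)>1$, we get
\begin{equation}\label{eq:local}
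|X_t-\psi^n_{s,t}(X_s)|\le C|I|^{\mu_1}+C\eps_n^\kappa .
\end{equation}

Let $X'$ be a second solution with the same initial data. Choose $R$ and $\mu_1$ to suit both. Fix a dyadic rational $t\in(s_0,1]$. For large $k$, let $t_0<\dots<t_l=t$ be the points of $2^{-k}\Z\cap[s_0,t]$. The flow property gives
\[
X_t-\psi^n_{t_0,t}(X_{t_0})=\sum_{i<l}\Big(\psi^n_{t_{i+1},t}(X_{t_{i+1}})-\psi^n_{t_{i+1},t}\big(\psi^n_{t_i,t_{i+1}}(X_{t_i})\big)\Big),
\]
and the same identity holds for $X'$. Also $|X_{t_0}-X'_{t_0}|\le C2^{-kh}$.

Put $\theta=1-2d/p$. Apply \eqref{eq:holder} and \eqref{eq:local}, and let $n\to\infty$ along the indices for which \eqref{eq:holder} holds. We obtain
\[
|X_t-X'_t|\le C\Theta\,2^{2k/p}\big(2^{k(1-\theta\mu_1)}+2^{-kh\theta}\big).
\]
For $p$ large, the right-hand side tends to zero as $k\to\infty$. Hence $X=X'$.

Finally, every limit point of $(X^n)$ is a solution, so the whole sequence converges. Each $X^n$ is adapted to the completed filtration of $B$, and therefore so is the limit.
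\end{proof}

\begin{remark}\label{rem:simple}
Let $\omega\in\widehat\Omega$, and let $X$ be any path with $\Lambda_{\nu;[s_0,1]}(X)<\infty$ for some $\nu>1/2$. By \eqref{eq:path1}, the limits $D^w$ exist and are $O(|t-s|^{1/2+H+|w|h})$. If $H>1/4$, we may take $\delta$ so small that $1/2+H+h>1$. Then $X$ is a solution if and only if
\[
X_t-\cE_{s,t}(X_s)-D^\emptyset_{s,t}=O(|t-s|^\mu)\quad\text{for some }\mu>1 .
\]
For $H>1/3$ this covers all paths that are controlled by $B$, with Gubinelli derivative $\sigma(X)$ and remainder exponent above $1-H$, and that satisfy the integral equation \eqref{eq:main}.

For an adapted solution, in either regime, Corollary \ref{cor:reg} shows that $f\mapsto\sum_j\cI^w(f_j(X))$ is continuous in probability on $L_\infty\cC^\alpha$. So any smooth sequence converging to $b$ in that space yields the same $D^w$.
\end{remark}

\section{The weak regime}\label{sec:weak}
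In this section $\mathbf A_{\rm lift}$ and $\mathbf A_{\rm weak}$ are in force, so $\gamma=\gamma_0$. Let $\sigma^n$ be mollifications of $\sigma$, so that $\|\sigma^n\|_{\cC^N}\le M$ and $\sigma^n\to\sigma$ in $\cC^{N-1}$. After decreasing $\lambda$, we may assume that all $\sigma^n$ are elliptic with constant $\lambda$. Let $X^n$ be the solution from $(s_0,x_0)$ given by Lemma \ref{lem:det} with coefficients $b^n$ and $\sigma^n$. A tilde marks objects built from $\sigma^n$.

\subsection{Weak existence}
\begin{proof}[Proof of existence in Theorem \ref{thm:weak}]
Let $Q_n$ be the largest of the three quantities
\[
\|\bB\|_h,\qquad\sup_j\eps_j^{-\kappa}\sn{b_j(X^n)}_{\gamma;[s_0,1]},\qquad\sup_{s_0\le s<t\le1}\frac{|\tilde\cR_{s,t}(X^n,\cI(b^n(X^n)))|}{|t-s|^{\mu_0}} .
\]
By Lemma \ref{lem:apriori}, Lemma \ref{lem:det}(i) and \eqref{eq:chen}, on $\Omega_K\cap\{\eta\le K\}$ the variable $Q_n$ is bounded by a constant independent of $n$. The probability of this event tends to $1$ as $K\to\infty$, uniformly in $n$. So $(Q_n)$ is tight. Since $Q_n$ controls the $h$-H\"older norm of $X^n$, the tuples $(X^n,W,\bB,Q_n)$ are tight in the uniform topology.

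By Skorokhod's theorem, copies of these tuples converge almost surely along a subsequence to some $(\bar X,\bar W,\bar\bB,\bar Q)$. The pair $(\bar W,\bar\bB)$ has the law of $(W,\bB)$, so $\bar\bB$ is the given functional of $\bar W$. The increments of $W$ after time $t$ are independent of $(X^n,W)|_{[0,t]}$, and this property passes to the limit. Thus $\bar W$ is a Wiener process for the completed filtration generated by $(\bar X,\bar W)$.

The copies of $Q_n$ are almost surely bounded in $n$. Dominated convergence in $j$ shows that the copies of $\cI^w_{s,t}(b^n(X^n))$ converge to $\sum_j\cI^w_{s,t}(b_j(\bar X))=O(|t-s|^\gamma)$, computed with $\bar\bB$. The coefficients $\sigma^n_w$ and $\sigma^n_{u,v}$ converge uniformly. Hence \eqref{eq:sol} holds for $\bar X$ with $\mu=\mu_0$.
\end{proof}

\subsection{Uniqueness in law}
\begin{proof}[Proof of uniqueness in Theorem \ref{thm:weak}]
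Let $H>1/4$, let $\bB$ be the canonical lift, and let $X$ be any weak solution. Construct $X^n$ on the same probability space. The law of $(X^n,B)$ does not depend on this space. It therefore suffices to prove that $(X^n,B)\to(X,B)$ in law.

\emph{Step 1: a controlled approximation.} Fix a small $\tau\in(0,1/2)$ and a dyadic length $\ell$. The grid $\ell\Z$ cuts $[s_0,1]$ into \emph{steps}. We define a control $\su$ and a process $\tilde X$ inductively over the steps. The process $\tilde X$ starts from $(s_0,x_0)$ and has drift $b^n+\sigma^n\su$ and diffusion coefficient $\sigma^n$. Write $Z=X-\tilde X$. On a step with left endpoint $s$, set
\[
\su_t=\ell^{-1}\one_{|Z_s|\le\tau\ell}\;\big((\sigma^n)^\top(\sigma^n(\sigma^n)^\top)^{-1}\big)(\tilde X_s)\,Z_s ,
\]
and set $\su=0$ before $s_0$. Since $Z_{s_0}=0$, the control vanishes on the first step, so it is constant between points of $\ell\Z$. It is adapted, and $|\su|\le C_0\tau\le1$ with $C_0=C_0(M,\lambda,d,d_0)$.

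Let $\sU_t=\int_0^t\su_r\,dr$. We claim that, for bounded continuous $F$,
\begin{equation}\label{eq:girsanov}
|\E F(\tilde X,B+\sU)-\E F(X^n,B)|\le C\tau\|F\|_\infty ,
\end{equation}
with $C$ independent of $n$, $\ell$ and $\tau$.

By the inversion formula for $K_H$ (see \cite{NO}), we have $\sU_t=\int_0^tK_H(t,r)\vartheta_r\,dr$. Here $\vartheta=\su$ if $H=1/2$, and otherwise
\[
\vartheta_t=c'_H\,t^{H-1/2}\int_0^t(t-r)^{-1/2-H}r^{1/2-H}\su_r\,dr .
\]
Thus $\vartheta$ is adapted and $|\vartheta|\le C\tau$. By Girsanov's theorem, the laws of $B+\sU$ and $B$ are within $C\tau$ of each other in total variation.

For a continuous path $y$, let $y^k$ be its piecewise linear interpolation on $2^{-k}\Z$. Let $\Gamma^k(y)$ be the solution of $dx=b^n_t(x)\,dt+\sigma^n(x)\,dy^k$ from $(s_0,x_0)$. Along a subsequence, the iterated integrals of $B^k$ converge almost surely to $\bB$ in the $h$-H\"older metric. Moreover $\sU^k=\sU$ once $2^{-k}\le\ell$. By Lemma \ref{lem:det}, along this subsequence $\Gamma^k(B)\to X^n$ and $\Gamma^k(B+\sU)\to\tilde X$ almost surely. Applying the total variation bound to $y\mapsto F(\Gamma^k(y),y)$ and letting $k\to\infty$ proves \eqref{eq:girsanov}.

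\emph{Step 2: $\tilde X$ stays close to $X$.} Take $n$ so large that
\[
\|\sigma-\sigma^n\|_{\cC^{N-1}}\le\ell^2,\qquad\eps_n^\kappa\le\ell^2 .
\]
Consider three tame variables: that of Lemma \ref{lem:apriori} for $\tilde X$, that of Corollary \ref{cor:reg} for $X$, and that of Proposition \ref{prop:reg} for $(X,\tilde X)$ with $m=\ell$. In each case $f=b$. Let $\Omega'$ be the subset of $\Omega_K$ on which these variables are at most $K$ and $X$ satisfies \eqref{eq:sol} with $C=K$ and $\mu=1+1/K$. Then $\P(\Omega')\ge1-\pi_K$, where $\pi_K\to0$ as $K\to\infty$ and $\pi_K$ does not depend on $\tau,\ell,n$.

We work on $\Omega'$, with $\ell\le(C_*K)^{-1/\gamma}$. On every step $J$ we have $\Lambda_{\gamma;J}(X)+\tilde\Lambda_{\gamma;J}(\tilde X)\lesssim1$. The expansions of $X$ and $\tilde X$ on $J$ have remainders $O(\ell^{1+1/K})$ and $O(\ell^{\mu_0})$ respectively.

Consider a step $[s,s']$ with $|Z_s|\le\tau\ell$. Let $T\in(s,s']$ be maximal such that $|Z|\le\ell$ on $[s,T]$. We have $1\wedge2^j\ell\le(2^j\ell)^{1/2+\kappa}$, and $2^{j(1/2+\kappa)}\|b_j\|_\infty\lesssim\eps_j^{3\kappa-1/2}$ by \eqref{eq:bj}. So for dyadic $I\subset[s,T]$, Proposition \ref{prop:reg}(b) gives
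\begin{align*}
|\cI^w_I(b_j(X)-b_j(\tilde X))|&\lesssim|I|^{|w|h}\eps_j^{3\kappa}\big(\sqrt{1+j}\;\ell^{1/2+\kappa}|I|^{1/2}+\one_{\eps_j<|I|}|I|\big)\\
&\lesssim\eps_j^\kappa\,\ell^{1/2+\kappa}|I|^{1/2+|w|h}.
\end{align*}
We use this and \eqref{eq:dyadic} for $j\le n$, and Corollary \ref{cor:reg} for $j>n$. For $t\in[s,T]$ we get
\[
|D^w_{s,t}-\cI^w_{s,t}(b^n(\tilde X))|\lesssim\ell^{1+\kappa}+\eps_n^\kappa\lesssim\ell^{1+\kappa}.
\]

The remaining terms of the two expansions satisfy
\begin{align*}
\cE_{s,t}(X_s)-\tilde\cE_{s,t}(\tilde X_s)&=Z_s+O(\ell^{1+h}),\\
\big(\cG^w_{s,t}(X_s)-\tilde\cG^w_{s,t}(\tilde X_s)\big)D^w_{s,t}&=O(\ell^{1+\gamma}),\\
\sum_w\tilde\cG^w_{s,t}(\tilde X_s)\,\cI^w_{s,t}\big(\sigma^n(\tilde X)\su\big)&=\frac{t-s}\ell Z_s+O(\ell^{1+h}).
\end{align*}
Subtracting the expansions, with $\kappa'=\kappa\wedge(1/K)\wedge(\mu_0-1)$, we obtain
\[
\Big|Z_t-\Big(1-\frac{t-s}\ell\Big)Z_s\Big|\le C_K\ell^{1+\kappa'},\qquad t\in[s,T].
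\]

Choose $\ell$ so small that $C_K\ell^{\kappa'}\le\tau$. Then $|Z|\le2\tau\ell<\ell$ on $[s,T]$, which forces $T=s'$. Furthermore $|Z_{s'}|\le\tau\ell$, because either $s'-s=\ell$, or $s=s_0$ and $Z_s=0$. By induction over the steps, $\sup|Z|\le\ell$ on $\Omega'$.

\emph{Step 3: conclusion.} Let $F$ be bounded and Lipschitz. Steps 1 and 2, together with $|\sU|\le C_0\tau$, give
\[
\limsup_{n\to\infty}|\E F(X,B)-\E F(X^n,B)|\le C_F(\ell+\tau+\pi_K),
\]
where $C_F$ does not depend on $\ell,\tau,K$. Let $\ell\to0$, then $\tau\to0$ and $K\to\infty$.
\end{proof}

\appendix
\section{Technical tools}
We use two results of rough path theory. First, an $h$-rough path with $\|\bB\|_h\le K$ is the uniform limit of the iterated integrals $\bB^k$ of Lipschitz paths with $\|\bB^k\|_h\le C(K)$ \cite[Chapter~8]{FV}. Second, we use Davie's estimate \cite{Dav08} in the form of \cite[Corollary~10.15]{FV}.

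\begin{proposition}\label{prop:davie}
Let $\beta\in(1/h,N+1]$, and let $V=(V_i)$ be finitely many vector fields of class $\cC^{\beta-1}$. Let $Z$ be a Lipschitz path on an interval $J$ with $|J|\le\ell$. Suppose that its iterated integrals satisfy $|\bZ^w_{s,t}|\le K'(|t-s|/\ell)^{|w|h}$ for $1\le|w|\le N$. If $dy=V(y)\,dZ$, then
\[
\Big|y_t-\sum_{|w|\le N}V_w(y_s)\bZ^w_{s,t}\Big|\le C\big(|t-s|/\ell\big)^{\beta h},\qquad[s,t]\subset J,
\]
where $V_{i_1\cdots i_k}=V_{i_1}\cdots V_{i_k}\mathrm{id}$. The constant $C$ depends only on $K'$, $h$, $\beta$, $\|V\|_{\cC^{\beta-1}}$ and the dimensions.
\end{proposition}

\begin{proof}[Proof of Lemma \ref{lem:det}]
We may assume $\beta\le N+1$. In Steps 1--3 the path $B$ is Lipschitz and $\bB$ consists of its iterated integrals. The constants depend on $B$ only through $\|\bB\|_h$.

\emph{Step 1: the joint lift.} Let $g$ be bounded, with $\sn g_{\nu;J}\le2A$ and $|J|\le\ell:=A^{-1/\nu}$. Let $\bZ$ be the iterated integrals of $Z=(B,\int g\,dr)$. Call the letters that belong to $\int g\,dr$ \emph{new}. We claim that for a word $w$ with $|w|\le N$ containing $k$ new letters,
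\begin{equation}\label{eq:joint}
|\bZ^w_{s,t}|\lesssim(A|t-s|^\nu)^k\,|t-s|^{(|w|-k)h},\qquad[s,t]\subset J .
\end{equation}
For $k=0$ this is the bound on $\bB$. For $k=1$, the integral has the form $\int_s^t\bB^u_{s,r}g^i_r\bB^v_{r,t}\,dr$, and the claim follows from \eqref{eq:twosided}.

For $k\ge2$ we use induction on $|w|$, as in Lyons' extension theorem. By Chen's identity and the induction hypothesis, $\bZ^w_{s,t}-\bZ^w_{s,r}-\bZ^w_{r,t}$ is bounded by the right-hand side of \eqref{eq:joint}. The exponent there is at least $2\nu>1$. We may therefore sum these defects over successive bisections of $[s,t]$. The sum of $\bZ^w$ over the intervals of the $l$-th bisection tends to zero as $l\to\infty$, because $Z$ is Lipschitz and $|w|\ge2$. This proves \eqref{eq:joint}.

In particular $|\bZ^w_{s,t}|\lesssim(|t-s|/\ell)^{|w|h}$, so Proposition \ref{prop:davie} applies to $Z$.

\emph{Step 2: the expansion.} Take $g=c(X)$. The equation for $X$ is driven by $Z$. Its vector fields are the columns of $\sigma$ and the constant coordinate fields. Apply Proposition \ref{prop:davie} with exponent $N+1$. The words without new letters give $\cE_{s,t}(X_s)$. Those with one new letter give $\sum_w\cG^w_{s,t}(X_s)\cI^w_{s,t}(g)$. By \eqref{eq:joint}, the others contribute $O((|t-s|/\ell)^{2\nu})$. This is the first bound in (i). The second follows because $(|t-s|/\ell)^\nu=A|t-s|^\nu$.

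\emph{Step 3: the Jacobian.} Take $g=(c,\nabla c)(X)$. For $s\in J$, the matrix $Y_t=\nabla\psi_{s,t}(X_s)$ satisfies
\[
dY=\nabla c_t(X)Y\,dt+\sum_i\nabla\sigma_{\cdot i}(X)Y\,dB^i,\qquad Y_s=\I .
\]
So $(X,Y)$ solves an equation driven by $Z$. After a cutoff outside $\{|Y-\I|\le1\}$, its vector fields are bounded in $\cC^{\beta-1}$. Proposition \ref{prop:davie} gives $|Y_t-\I|\lesssim(|t-s|/\ell)^h$ until $Y$ leaves this set. Hence it does not leave for $t-s\le c_0\ell$, with $c_0>0$ a constant. If $\sn g_{\nu;J}\le2A$ for all $J\subset[s_0,1]$ with $|J|\le\ell$, the chain rule yields
\begin{equation}\label{eq:jac}
\sup_t|\nabla\psi_{s_0,t}(x)|\le\exp(CA^{1/\nu}).
\end{equation}

\emph{Step 4: passage to the limit.} Let $B^k$ be as in the statement, and let $\psi^k$ be the corresponding flows. Steps 2 and 3 apply with $A=C(1+\|c\|_{L_\infty\cC^1})$. So the $\psi^k$ are Lipschitz in space, and $h$-H\"older in time, uniformly in $k$. With $\mu'=2\nu\wedge(N+1)h\wedge(1+h)>1$ and a constant $C_c$ depending on $c$, we also have
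\[
|\psi^k_{s,t}(x)-\Psi_{s,t}(x)|\le C_c\big(|t-s|^{\mu'}+\|\bB^k-\bB\|_\infty\big),\qquad\Psi_{s,t}(x):=\cE_{s,t}(x)+\int_s^tc_r(x)\,dr .
\]
Let $\Psi^{(l)}_{s,t}$ be the composition of the maps $\Psi$ along the partition of $[s,t]$ into $l$ equal parts. Telescoping with the Lipschitz flow $\psi^k$ gives
\[
|\psi^k_{s,t}(x)-\Psi^{(l)}_{s,t}(x)|\le C_c\,l\big(l^{-\mu'}+\|\bB^k-\bB\|_\infty\big).
\]
Hence $\psi^k$ converges uniformly to a continuous flow $\psi$, and $\psi=\lim_l\Psi^{(l)}$. This shows that $\psi$ does not depend on the sequence $(B^k)$ and has the stated measurability.

Now take a sequence with $\|\bB^k\|_h\le C(K)$. For fixed $x$, the functions $g^k=(c,\nabla c)(\psi^k_{s_0,\cdot}(x))$ are bounded and converge uniformly. So their seminorms $\sn{g^k}_{\nu;J}$, computed with $\bB^k$, converge uniformly in $J$. Indeed, short intervals contribute at most $C_c|t-s|^{1-\nu}$, and on the others the integrals converge uniformly. The same holds for the component $c(\psi^k_{s_0,\cdot}(x))$ alone. Thus (i) follows from Step 2.

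Finally, \eqref{eq:jac} gives $\limsup_k\sup_t|\nabla\psi^k_{s_0,t}(x)|\le\exp(CA(x)^{1/\nu})$ for every $x$. These gradients are bounded uniformly in $k$ and $x$. Integrating along the segment from $x$ to $y$ and applying the reverse Fatou lemma proves (ii).
\end{proof}

\end{document}
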